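\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\wY}{\widehat Y}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dv}{div}

\title{Knotted wires span infinitely many minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth tubular neighborhood of a nontrivial knot or link in $\R^3$, whatever its shape, spans infinitely many compact, almost properly embedded free boundary minimal surfaces. More generally, an isotopy class of bodies in $\R^3$ forces infinitely many such surfaces if and only if the fundamental group of the exterior is not free. In $\R^{n+1}$ with $3\leq n+1\leq 7$, we prove that one unstable solution already forces infinitely many solutions. The proof combines area minimization in a universal cover with min-max theory on manifolds with cylindrical ends.
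\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background from compact manifolds}
In 1982 Yau \cite{Yau} conjectured that a closed three-manifold always contains infinitely many minimal surfaces. After the work of Marques--Neves \cite{MN} on positive Ricci curvature and of Irie--Marques--Neves \cite{IMN} on generic metrics, Song \cite{Song} proved this for all metrics in dimensions $3$ to $7$. Using the regularity theory of Li--Zhou \cite{LZ}, Wang \cite{Wang} obtained the same conclusion for free boundary minimal hypersurfaces in compact manifolds with boundary. In particular, it holds \emph{inside} every bounded smooth Euclidean domain of these dimensions.

Without compactness the conclusion can fail. For complete manifolds without boundary that are thick at infinity, Song \cite{SongD} showed that the number of closed minimal hypersurfaces of saddle type is zero or infinite, and both cases occur.

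\subsection{Question and main results for exterior domains}
The classical free boundary problem is posed \emph{outside} a solid, such as a wire of positive thickness. By a \emph{body} we mean a compact smooth domain $W\subset\R^{n+1}$, possibly disconnected, whose complement is connected. We write $X=\R^{n+1}\setminus\Int W$.

\begin{definition}\label{def:film}
A \emph{film} spanned by $W$ is a compact, connected, smoothly embedded minimal hypersurface $\Gamma\subset X$ with $\partial\Gamma\subset\partial W$ that meets $\partial W$ orthogonally along $\partial\Gamma$.
\end{definition}

The interior of a film is allowed to touch $\partial W$. Thus films are the almost properly embedded free boundary minimal hypersurfaces of \cite{LZ}.

Minimizing discs spanning a closed surface were found by Courant--Davids \cite{CD} in 1940; see also \cite[Chapter VI]{Cou} and \cite{Tol}. Alt--Tomi \cite{AT} proved finiteness results for minimizers when the supporting surface is analytic. Non-compact solutions outside a ball are studied in \cite{MM,Koz}.

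A convex body spans no film, so the analogue of Yau's conjecture is false for some exteriors. One can still ask when topology forces it.

\begin{question}\label{ques}
For which bodies $W\subset\R^3$ does every body isotopic to $W$ span infinitely many films?
\end{question}

We are not aware of any body that was known to have this property. Our main result answers the question completely.

\begin{theorem}\label{thm:main}
Let $W\subset\R^3$ be a body. Every body isotopic to $W$ spans infinitely many films if and only if $\pi_1(\R^3\setminus W)$ is not a free group.
\end{theorem}

The group of a link is free exactly when the link is trivial \cite[Chapter 1]{Hil}. This gives the following.

\begin{corollary}
Every smooth tubular neighborhood of a nontrivial knot or link in $\R^3$ spans infinitely many films. Every trivial link has a tubular neighborhood that spans only finitely many.
\end{corollary}

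The existence half of Theorem \ref{thm:main} is a special case of the next result.

\begin{theorem}\label{thm:general}
Let $3\leq n+1\leq7$, and let $W\subset\R^{n+1}$ be a body that spans only finitely many films. Then:
\begin{enumerate}
\item every film is stable;
\item $\pi_1(\R^{n+1}\setminus W)$ is a free product of copies of $\Z$ and $\Z/2$ (possibly the trivial group).
\end{enumerate}
\end{theorem}

No genericity or convexity is assumed. We do not control the topological type or the homology class of the films, and we do not rule out interior touching.

\subsection{Difficulties}
The exterior $X$ has infinite min-max widths. If one truncates it by a large sphere and applies \cite{Wang}, the resulting hypersurfaces may all have boundary on that sphere. What is needed instead is a bounded region enclosed by $\partial W$ and by locally minimizing films. The obvious film on a knotted wire, an area-minimizing Seifert surface, does not separate $X$ and so encloses nothing. Since all knot exteriors have the same homology, the enclosing films have to be detected by the fundamental group.

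A second difficulty comes from touching. Cutting along a film that touches $\partial W$ produces a pinched space, and we must minimize area in such spaces and in covering spaces. We handle this by attaching a collar behind each cut. The result is a smooth manifold in which constrained minimizers turn out to be unconstrained local minimizers. A single statement, Proposition \ref{prop:min}, then covers every minimization in the paper.

\subsection{Outline of the proof}
Suppose that $W$ spans finitely many films. There are two steps.
\begin{itemize}
\item No bounded region is enclosed by $\partial W$ and locally minimizing films. In a smallest such region any two films would meet and would have large area. This is incompatible with the linear growth of the widths obtained by attaching cylindrical ends. The scheme of this step is due to Song \cite{Song}, and the min-max input is Wang's free boundary version \cite{Wang}.
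\item After cutting along a maximal disjoint family of locally minimizing films, $X$ becomes simply connected. Otherwise its universal cover contains several copies of a large sphere. A least area hypersurface separating one copy from the others would descend to one more locally minimizing film.
\end{itemize}
The second step is a free boundary relative of the results on the topology of the region outside a horizon \cite{MSY,EGP}. Its cut-and-paste argument is of the type used in \cite{FHS}, and covering spaces were used to model soap films in \cite{Bra}. Van Kampen's theorem then computes $\pi_1(X)$. For the converse half of Theorem \ref{thm:main}, we drill hourglass-shaped tunnels through convex bodies.

Section \ref{sec:pre} describes the cutting procedure and constructs area minimizers. Section \ref{sec:minmax} carries out the first step, and Section \ref{sec:proof} proves the main theorems. Appendices \ref{app:barrier} and \ref{app:arith} contain a barrier lemma and an arithmetic lemma.

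\section{Preliminaries on films}\label{sec:pre}

In this section and the next, $3\leq n+1\leq 7$ and \emph{the body $W$ spans only finitely many films}. We write $|\cdot|$ for $n$-dimensional area. Fix a closed round ball $B$ containing $W$ in its interior, and put
\[
M=X\cap B,\qquad S=\partial B .
\]
Every film has non-empty boundary and lies in the convex hull of $W$. Hence it lies in $M\setminus S$.

\subsection{Sides and foliated collars}
For a film $\Gamma$, let $\Gamma^\perp$ be the space of pairs $(x,v)$, where $v$ is a unit normal to $\Gamma$ at $x$. A \emph{side} of $\Gamma$ is a connected component $\sigma$ of $\Gamma^\perp$. A two-sided film has two sides, each of area $|\Gamma|$. A one-sided film has one side, of area $2|\Gamma|$.

Since $\Gamma$ is orthogonal to $\partial W$ along $\partial\Gamma$, there is a smooth map $\Phi:\Gamma^\perp\times(-\epsilon,\epsilon)\to\R^{n+1}$ with
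\[
\Phi((x,v),t)=\Phi((x,-v),-t)=x+tv+O(t^2),\qquad
\Phi\big(\partial\Gamma^\perp\times(-\epsilon,\epsilon)\big)\subset\partial W .
\]
For small $\epsilon$ it induces an embedding of the normal $\epsilon$-bundle, whose image contains a neighborhood of $\Gamma$ in $X$. We use $(y,t)\in\sigma\times(-\epsilon,\epsilon)$ as coordinates, with the flat metric pulled back by $\Phi$.

\begin{definition}
A point $(x,v)\in\sigma$ is \emph{blocked} if $x\in\Int\Gamma\cap\partial W$ and $v$ points into $W$. A side with no blocked point is \emph{clear}.
\end{definition}

Near a blocked point we have $W=\{t\geq f(y)\}$, where $f\geq0$ is smooth. Near the opposite point $(x,-v)$, the body $W$ is contained in $\{t\leq0\}$. So if $\sigma$ is clear and $\epsilon$ is small, then $\Phi$ embeds $\sigma\times(0,\epsilon)$ in $X$, and the image meets $\partial W$ only along $\partial\sigma\times(0,\epsilon)$.

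Let $\eta$ be the outward conormal of $\sigma$ and let $L=\Delta+|A|^2$. The second variation of area is
\[
Q(u)=\int_\sigma\big(|\nabla u|^2-|A|^2u^2\big)-\int_{\partial\sigma}qu^2,
\]
where $q$ is a smooth function given by the curvature of $\partial W$. A side is \emph{stable} if $Q\geq0$ on all functions. A film is \emph{stable} if the same form is non-negative on all normal vector fields. Normal fields of $\Gamma$ lift to functions on $\sigma$, so a film with a stable side is stable.

For a small function $u$ on $\sigma$, let $\nu_u$ be the unit normal of its graph that points towards increasing $t$. Let $H(u)$ be the mean curvature of the graph, that is, the tangential divergence of $\nu_u$. Along the boundary, let $\Theta(u)$ be the inner product of $\nu_u$ with the unit normal of $\partial W$ pointing into $W$. Then $H(0)=0$, $\Theta(0)=0$, and
\begin{equation}\label{eq:lin}
H'(0)u=-Lu,\qquad \Theta'(0)u=-\partial_\eta u+qu .
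\end{equation}

\begin{definition}
Let $\sigma$ be a clear side.
\begin{itemize}
\item It is \emph{contracting} if it is stable and a neighborhood of $\sigma$ in $\{t\geq0\}$ is smoothly foliated by hypersurfaces $\sigma_s$, $0\leq s<\delta$, with $\sigma_0=\sigma$, such that each $\sigma_s$ is orthogonal to $\partial W$ along its boundary and, for $s>0$, has nowhere vanishing mean curvature vector pointing towards $\sigma$.
\item It is \emph{expanding} if there are arbitrarily small positive smooth functions on $\sigma$ whose graphs have area less than $|\sigma|$.
\end{itemize}
A film is \emph{contracting} if all its sides are contracting.
\end{definition}

The interior of a contracting film does not touch $\partial W$. The following foliation argument is standard; compare \cite{BBN}, \cite{Song} and \cite[Lemmas 2.5 and 2.6]{Wang}.

\begin{lemma}\label{lem:sides}
Every clear side is contracting or expanding.
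\end{lemma}

\begin{proof}
Let $\lambda_1<\lambda_2$ be the first two eigenvalues of $Q$, and let $\phi>0$ be the first eigenfunction, with $\int\phi^2=1$. If $\lambda_1<0$, the graphs of small positive multiples of $\phi$ show that $\sigma$ is expanding.

Suppose $\lambda_1\geq0$. Consider the map
\[
(u,c)\longmapsto\Big(H(u)-c\phi,\ \Theta(u),\ \int_\sigma u\phi\Big)
\]
from a neighborhood of $0$ in $C^{2,\alpha}(\sigma)\times\R$ to $C^{\alpha}(\sigma)\times C^{1,\alpha}(\partial\sigma)\times\R$. By \eqref{eq:lin}, its linearization at $0$ is Fredholm of index zero. If $(u,c)$ is in the kernel, then pairing $-Lu=c\phi$ with $\phi$ gives $c=0$, and then $u=0$ because $\lambda_2>0$. By the inverse function theorem and elliptic regularity, there is a smooth family $(u_s,c(s))$ with
\[
H(u_s)=c(s)\phi,\qquad\Theta(u_s)=0,\qquad u_s=s\phi+O(s^2).
\]
The graphs $\sigma_s$ of $u_s$, for small $s\geq0$, foliate a one-sided neighborhood of $\sigma$.

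If $s>0$ and $c(s)=0$, then $\sigma_s$ is a film, because $\sigma$ is clear. There are finitely many films, so $c$ has a strict sign on some interval $(0,\delta)$. If the sign is positive, $\sigma$ is contracting. If it is negative, $|\sigma_s|$ is strictly decreasing and $\sigma$ is expanding.
\end{proof}

\subsection{Cutting along films}
Let $\cF$ be a family, possibly empty, of pairwise disjoint films. To \emph{cut $M$ along $\cF$}, replace each $\Gamma\in\cF$ by $\Gamma^\perp$, so that a neighborhood of a side $\sigma$ becomes
\[
\{(y,t)\in\sigma\times[0,\epsilon):\ \Phi(y,t)\in X\}.
\]
The connected components of the resulting compact space are called \emph{pieces}. The \emph{faces} of a piece $Y$ are the sides it contains, together with $S$ if $S\subset Y$. The face $S$ is never called contracting. The complement $Y^\circ$ of the faces is a relatively open subset of $X$, disjoint from the members of $\cF$. So $Y$ can be cut further along films contained in $Y^\circ$.

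If no face has a blocked point, $Y$ is a manifold with corners. Near a blocked point it is the pinched set $\{0\leq t\leq f(y)\}$. To remove the pinching, attach to each side $\sigma$ in $Y$ the \emph{whole} collar
\[
C_\sigma=\sigma\times(-\epsilon,0),
\]
whether or not its image under $\Phi$ meets $W$. To $S$ attach a thin open shell $C_S$ outside $B$. Call the result $\wY$.

The space $\wY$ is a connected flat manifold with smooth boundary. Indeed, near a blocked point it is $\{t\leq f(y)\}$, and near $\partial\sigma$ it is $\sigma\times(-\epsilon,\epsilon)$. All other points of a face are interior points of $\wY$. Near each boundary point, $\wY$ is isometric to a relatively open subset of $X$.

Since $\wY$ deformation retracts onto $Y$, each connected covering space of $Y$ extends to a covering space of $\wY$. We keep the same notation for such a covering space. Its faces are the components of the preimages of the faces.

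\subsection{Construction of area minimizers}
Let $Y$ be a piece or a connected covering space of a piece. Let $F$ be a compact face, and let $F'$ be the union of the other faces. A measurable set $E\subset\wY$ is \emph{admissible for $F$} if it contains $C_F$ and is disjoint from all the other collars. We identify sets that differ by a null set.

Let $P(E)$ be the perimeter of $E$ in $\Int\wY$; area lying on $\partial\wY$ is not counted. A \emph{minimizer} is an admissible set of least perimeter. Two admissible sets are always available, and they satisfy
\begin{equation}\label{eq:trivial}
P(C_F)\leq|F|,\qquad P(C_F\cup Y)\leq|F'| .
\end{equation}

We use the following regularity theorem; see \cite{Sim} for the interior and \cite{GJ,Gru} for the boundary. Let $\Omega\subset\R^{n+1}$ be a smooth open domain with $n+1\leq7$. Suppose that $E\subset\Omega$ minimizes perimeter in $\Omega$ under modifications compactly supported in a relatively open set $U\subset\overline\Omega$. Then, in $U$, the closure of $\partial^*E\cap\Omega$ is a smooth embedded minimal hypersurface. Its boundary is its intersection with $\partial\Omega$, and it meets $\partial\Omega$ orthogonally.

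\begin{proposition}\label{prop:min}
Minimizers exist. Let $E$ be any minimizer, and let $\Sigma$ be the closure of $\partial^*E\cap\Int\wY$. Then:
\begin{enumerate}
\item $\Sigma\subset Y$ is a compact, smooth, two-sided minimal hypersurface, possibly empty or disconnected, that meets $\partial\wY$ orthogonally and exactly along $\partial\Sigma$;
\item each component of $\Sigma$ either lies in $Y^\circ$ or is a face lying over a clear side;
\item if no component lies in $Y^\circ$, then either $E=C_F$ and $\Sigma=F$, or $E=C_F\cup Y$ and $\Sigma=F'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Existence follows from \eqref{eq:trivial}, local compactness in $BV$, and lower semicontinuity.

(1) Clearly $\Sigma\subset Y$. We claim that near every point of $Y$ the set $E$ minimizes perimeter with no constraint. This is clear away from the faces. Let $y$ be a point of a face $G$, and let $U$ be the neighborhood given by Lemma \ref{lem:barrier}, small enough to meet no other collar. Let $E'$ differ from $E$ in a compact subset of $U$.

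If $G\neq F$, then $E'\setminus C_G$ is admissible, and the lemma gives $P(E'\setminus C_G)\leq P(E')$. If $G=F$, then $E'\cup C_F$ is admissible, and the lemma applied to $\wY\setminus E'$ gives $P(E'\cup C_F)\leq P(E')$. In both cases $P(E)\leq P(E')$, as claimed.

The regularity theorem now gives everything in (1) except compactness. The neighborhoods above can be taken to be lifts of finitely many neighborhoods in a compact piece. So the lower density estimate for minimizers holds in balls of a uniform radius. As $\Sigma$ is closed and has finite area, it is compact.

(2) Suppose that $\Sigma$ meets a face $G$ at $y$. A minimal hypersurface cannot touch a round sphere from inside, so $G$ lies over a side. Near $y$ we have $\Sigma\subset\{t\geq0\}$.

The point $y$ is not blocked. If it were, $\Sigma$ would leave $y$ in the direction of the inward normal of $\partial\wY$, which is $-\partial_t$, and would enter $\{t<0\}$.

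If $y\in\Int\wY$, the strong maximum principle shows that $\Sigma=G$ near $y$. The remaining case is $y\in\partial G$. There $\partial\Sigma$ is tangent to $\partial G$, and both hypersurfaces are orthogonal to $\partial\wY$, so they are tangent at $y$. Thus $\Sigma$ is locally the graph over $G$ of a function $u\geq0$ with $u(y)=0$ and $Du(y)=0$. Since both hypersurfaces are minimal, $u$ solves a linear elliptic equation. Hopf's boundary lemma gives $u\equiv0$ near $y$.

Hence $\Sigma\cap G$ is open and closed in both $G$ and $\Sigma$. It follows that $G$ is a component of $\Sigma$ and has no blocked point.

(3) Remove from $\wY$ the faces contained in $\Sigma$, together with their collars. By (2), each of these faces has a product neighborhood, so what remains is a connected manifold. On it $E$ has zero perimeter, so $E\cap Y$ is empty or all of $Y$.

In the first case $E=C_F$. Then $\Sigma$ is non-empty and contained in $F$, so $\Sigma=F$. In the second case $E=C_F\cup Y$. Then $\Sigma\subset F'$ and $\Sigma$ meets every face in $F'$, so $\Sigma=F'$.
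\end{proof}

\begin{corollary}\label{cor:alt}
Let $Y$ be a piece such that $Y^\circ$ contains no contracting film, and let $F$ be a face of $Y$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $F$ is contracting;
\item[(b)] all the other faces are contracting, and $|F'|<|F|$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $E$ be a minimizer. A component of $\Sigma$ in $Y^\circ$ would be a film with two clear sides. Neither side could be expanding, since moving the component to a nearby graph of smaller area would give an admissible set of smaller perimeter. By Lemma \ref{lem:sides} this film would be contracting, contrary to the hypothesis. So Proposition \ref{prop:min}(3) applies to every minimizer.

For the same reason, a face contained in $\Sigma$ is not expanding. It is clear, so it is contracting.

If $C_F$ is a minimizer, we obtain (a). Otherwise $C_F\cup Y$ is the only minimizer, all faces in $F'$ are contracting, and
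\[
|F'|=P(C_F\cup Y)<P(C_F)\leq|F|.\qedhere
\]
\end{proof}

\section{Min-max confined to a trap}\label{sec:minmax}

\subsection{Widths of a manifold with cylindrical ends}
We need one result from min-max theory. It was proved by Song \cite{Song} for closed hypersurfaces and by Wang in the free boundary setting.

\begin{theorem}[{\cite[Lemma 3.7 and Theorem 3.10]{Wang}}]\label{thm:wang}
Let $N^{n+1}$, $3\leq n+1\leq7$, be a compact connected Riemannian manifold with corners. Suppose that its boundary is the union of smooth hypersurfaces $\partial_0N$ and $T\neq\emptyset$ that meet orthogonally along $\partial T$. Suppose that $T$ is minimal. Suppose also that a neighborhood of $T$ in $N$ is foliated by $T$ and by hypersurfaces orthogonal to $\partial_0N$ whose mean curvature vectors are non-zero and point towards $T$. Let $A$ be the largest area of a component of $T$.

Then there are a constant $C$ and numbers $\omega_1,\omega_2,\dots$ such that, for all $p$,
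\begin{equation}\label{eq:growth}
\omega_{p+1}\geq\omega_p+A,\qquad pA\leq\omega_p\leq pA+Cp^{\frac1{n+1}},
\end{equation}
and
\begin{equation}\label{eq:real}
\omega_p=\sum_j m_j|\Gamma_j| .
\end{equation}
Here the $\Gamma_j\subset N\setminus T$ are finitely many disjoint, compact, connected, almost properly embedded minimal hypersurfaces with free boundary on $\partial_0N$, depending on $p$. The $m_j$ are positive integers, and $m_j$ is even if $\Gamma_j$ is one-sided.
\end{theorem}

The number $\omega_p$ is the $p$-width of the manifold obtained by attaching $T\times[0,\infty)$ to $N$. We use only the properties just listed.

\subsection{Non-existence of traps}

\begin{definition}
A \emph{trap} is a piece, for some family $\cF$, all of whose faces are contracting.
\end{definition}

A trap does not contain $S$. Since $M$ is connected and contains $S$, a trap has at least one face.

\begin{theorem}\label{thm:notrap}
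If $W$ spans only finitely many films, there is no trap.
\end{theorem}

Claims \ref{cl:area} and \ref{cl:frankel} below are the area bound and the Frankel property of Song's argument; compare \cite[Lemmas 2.11 and 2.12]{Wang}. Here both follow from Corollary \ref{cor:alt}.

\begin{proof}
Suppose that traps exist. There are finitely many, so we can choose a trap $N$ for which $N^\circ\subset\R^{n+1}$ is minimal under inclusion. Let $T$ be the union of its faces. Let $T_1$ be a face of largest area, and put $A=|T_1|$.

By minimality, cutting $N$ along films in $N^\circ$ never produces a trap. In particular $N^\circ$ contains no contracting film. So Corollary \ref{cor:alt} applies to every piece obtained by cutting $N$.

\begin{claim}\label{cl:one}
Let $\Gamma\subset N^\circ$ be a film. Each piece obtained by cutting $N$ along $\Gamma$ has exactly one side of $\Gamma$ as a face. No side of $\Gamma$ is contracting.
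\end{claim}

Each piece contains at least one side of $\Gamma$, because $N$ is connected. Suppose that one piece contains two sides $F_1$ and $F_2$. Then it is the only piece, and its other faces make up $T$. Apply Corollary \ref{cor:alt} with $F=F_1$. Since $|F'|=|\Gamma|+|T|>|F_1|$, alternative (b) fails, so $F_1$ is contracting. The same holds for $F_2$. Thus $\Gamma$ is a contracting film in $N^\circ$, which is impossible.

So each piece has exactly one new face. If that face were contracting, the piece would be a trap. This proves Claim \ref{cl:one}.

\begin{claim}\label{cl:area}
Every side of a film $\Gamma\subset N^\circ$ has area greater than $A$.
\end{claim}

Cut $N$ along $\Gamma$, take the piece containing $T_1$, and let $F$ be its new face. By Claim \ref{cl:one}, alternative (a) fails. Hence $|F|>|F'|\geq A$. All sides of $\Gamma$ have the same area, so Claim \ref{cl:area} follows.

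\begin{claim}\label{cl:frankel}
Any two films in $N^\circ$ intersect.
\end{claim}

Suppose that $\Gamma_1$ and $\Gamma_2$ are disjoint, and cut $N$ along both. Since $N$ is connected, some piece contains both a side $F_1$ of $\Gamma_1$ and a side $F_2$ of $\Gamma_2$. By Corollary \ref{cor:alt} with $F=F_1$, one of $F_1$ and $F_2$ is contracting. This contradicts Claim \ref{cl:one} and proves Claim \ref{cl:frankel}.

\medskip
All faces of $N$ are contracting, and in particular clear. So $N$ is a manifold with corners satisfying the hypotheses of Theorem \ref{thm:wang}, with $\partial_0N$ the closure in $N$ of $N^\circ\cap\partial W$. The hypersurfaces in \eqref{eq:real} lie in $N^\circ\subset X$, so they are films.

By Claim \ref{cl:frankel}, the sum \eqref{eq:real} has exactly one term. Its multiplicity is even if the film is one-sided. Hence every $\omega_p$ is an integer multiple of the area of a side of a film in $N^\circ$. There are finitely many such areas, and by Claim \ref{cl:area} all of them exceed $A$. Lemma \ref{lem:arith} now gives $\liminf\omega_p/p>A$, which contradicts \eqref{eq:growth}.
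\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Consequences of finiteness}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Cutting $M$ along a disjoint family of contracting films always leaves a single piece. Indeed, a piece not containing $S$ would be a trap, and Theorem \ref{thm:notrap} excludes this.

(1) Let $\Gamma$ be a film. Choose a maximal family of pairwise disjoint contracting films that are disjoint from $\Gamma$. Cut along this family and then along $\Gamma$, and let $Y$ be the piece containing $S$. The first cut left a single piece, so some side of $\Gamma$ is a face of $Y$. By maximality, $Y^\circ$ contains no contracting film. Apply Corollary \ref{cor:alt} with $F=S$. Alternative (a) fails, so that side of $\Gamma$ is contracting. Hence $\Gamma$ is stable.

(2) Let $\cF$ be a maximal family of pairwise disjoint contracting films, and let $Y_0$ be the single piece obtained by cutting along it.

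\begin{claim}\label{cl:sc}
$Y_0$ is simply connected.
\end{claim}

Suppose not. Let $Y$ be the universal cover of $Y_0$, with deck group $\Pi\neq1$. Since $n\geq2$, the sphere $S$ is simply connected. Its preimage therefore consists of copies of $S$, which $\Pi$ permutes freely. Fix one copy $F$.

Let $\rho$ be a positive integrable function on $\wY$. The minimizers for $F$ form a compact subset of $L^1_{\rm loc}$. Choose a minimizer $E$ for which $\int_E\rho$ is least, and let $\Sigma$ be as in Proposition \ref{prop:min}.

We first show that $E$ is disjoint from its translates. Let $1\neq\gamma\in\Pi$. Then $\gamma E$ is a minimizer for the face $\gamma F\neq F$. The set $E\setminus\gamma E$ is admissible for $F$, and $\gamma E\setminus E$ is admissible for $\gamma F$. Submodularity of the perimeter, applied to $E$ and the complement of $\gamma E$, gives
\[
P(E\setminus\gamma E)+P(\gamma E\setminus E)\leq P(E)+P(\gamma E).
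\]
So $E\setminus\gamma E$ is also a minimizer for $F$. By the choice of $E$, the set $E\cap\gamma E$ is null.

Consequently, near any common point, $\gamma\Sigma$ lies on one side of $\Sigma$. The strong maximum principle and Hopf's lemma, used as in Proposition \ref{prop:min}(2), show that they agree near that point. Thus a component of $\Sigma$ and a component of $\gamma\Sigma$ are equal or disjoint.

By Proposition \ref{prop:min}(2), $\Sigma$ contains no copy of $S$. Both $F$ and $F'$ contain one. So by Proposition \ref{prop:min}(3), $\Sigma$ has a component $\Sigma_0\subset Y^\circ$. It is compact, and each of its translates is equal to it or disjoint from it. Its projection is therefore an embedded hypersurface $\Gamma\subset Y_0^\circ$, finitely covered by $\Sigma_0$. This $\Gamma$ is a film whose interior does not touch $\partial W$, so its sides are clear.

Each side $\sigma$ of $\Gamma$ is covered by one of the two sides of $\Sigma_0$. If $\sigma$ were expanding, we could lift a nearby graph of smaller area to that side of $\Sigma_0$. Moving $\Sigma_0$ to the lifted graph would give an admissible set with perimeter less than $P(E)$. So by Lemma \ref{lem:sides}, $\Gamma$ is contracting. It is disjoint from all members of $\cF$, which contradicts maximality. This proves Claim \ref{cl:sc}.

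\medskip
The members of $\cF$ are properly embedded. So, up to homeomorphism, $M$ is obtained from $Y_0$ by attaching the normal interval bundle of each $\Gamma\in\cF$ along $\Gamma^\perp$. By Claim \ref{cl:sc}, all the attaching maps are trivial on fundamental groups. We apply van Kampen's theorem to one film at a time. A two-sided film contributes a free factor $\Z$. A one-sided film contributes a free factor $\pi_1(\Gamma)/\pi_1(\Gamma^\perp)=\Z/2$. Since $M$ is homotopy equivalent to $\R^{n+1}\setminus W$, this proves (2).
\end{proof}

\subsection{Bodies with finitely many films}
We now work in $\R^3$. Let $K$ be a smooth compact convex body whose boundary contains a flat disc. Let $\gamma_i:[-\ell_i,\ell_i]\to K$, for $1\leq i\leq g$, be disjoint embedded unit speed arcs with interiors in $\Int K$. We require each arc to begin and end with straight segments that meet the interior of the flat disc perpendicularly. The arcs may be knotted and linked in any way, and $g=0$ is allowed.

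Choose small positive continuous functions $r_i$ on $[-\ell_i,\ell_i]$, smooth in the interior, with
\begin{equation}\label{eq:hour}
s\,r_i'(s)>0\qquad\text{for }0<|s|<\ell_i .
\end{equation}
Remove from $K$ the disjoint tunnels
\[
\{\gamma_i(s)+w:\ w\perp\gamma_i'(s),\ |w|<r_i(s)\}.
\]
We let $r_i$ flare out at both ends, so that the wall of each tunnel joins the flat disc smoothly. We call the resulting body a \emph{drilled ball}.

\begin{lemma}\label{lem:drill}
The only films spanned by a drilled ball are the $g$ flat discs $\{s=0\}$.
\end{lemma}

\begin{proof}
These discs are films, because $r_i'(0)=0$. Let $W$ be the drilled ball and let $\Gamma$ be any film. By the convex hull property, $\Gamma\subset K$.

At a point of $\partial W\cap\partial K$, the outer normals of $W$ and $K$ agree. A film starting at such a point would leave $K$, so $\partial\Gamma\subset\Int K$. The convex hull property then gives $\Gamma\subset\Int K$. Thus $\Gamma$ lies in one tunnel $\{|s|<\ell_i,\ |w|\leq r_i(s)\}$.

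Regard $s$ as a function on this tunnel. Its level sets are flat discs, and $\nabla s\perp\nabla|w|$. Suppose that $s_0=\max_\Gamma s$ is positive.

At a point of $\partial\Gamma$, the inward conormal of $\Gamma$ is a positive multiple of $r_i'(s)\nabla s-\nabla|w|$. By \eqref{eq:hour}, $s$ increases in that direction wherever $s>0$. So the maximum is not attained on $\partial\Gamma$. It is therefore attained at an interior point, where $\Gamma$ touches a plane from one side. The strong maximum principle gives $s\equiv s_0$ on $\Gamma$. Then the maximum is attained on $\partial\Gamma$ after all, a contradiction.

Hence $s\leq0$ on $\Gamma$. In the same way $s\geq0$, so $\Gamma$ is the disc $\{s=0\}$.
\end{proof}

\begin{lemma}\label{lem:split}
For $1\leq j\leq k$, let $W_j$ be a body contained in the open unit ball centered at $(0,0,6j)$. Then every film spanned by $\bigcup_jW_j$ is a film spanned by a single $W_j$.
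\end{lemma}

\begin{proof}
A film $\Gamma$ lies in the cylinder $x_1^2+x_2^2\leq1$. Suppose that its boundary meets two of the bodies. Being connected, $\Gamma$ then meets a plane $x_3=h$ with $h=6j+3$.

The Hessian of $f=x_1^2+x_2^2-(x_3-h)^2$ has non-negative trace on every $2$-plane, so $f$ is subharmonic on $\Gamma$. The slab $|x_3-h|\leq2$ contains no point of $\partial\Gamma$. On the part of $\Gamma$ in the boundary of the slab we have $f\leq-3$, whereas $f\geq0$ where $x_3=h$. This contradicts the maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that some body isotopic to $W$ spans finitely many films. By Theorem \ref{thm:general}, $\pi_1(\R^3\setminus W)$ is a free product of copies of $\Z$ and $\Z/2$. By Alexander duality, its abelianization is isomorphic to $H^1(W;\Z)$, which is torsion-free. So there is no factor $\Z/2$, and the group is free.

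Conversely, suppose that the group is free. Then the compact manifold $V=X\cup\{\infty\}\subset\mathbb S^3$ has free fundamental group. Write it as a connected sum of prime manifolds $V_1\#\cdots\#V_k$. Each $V_j$ has free fundamental group, and by Alexander's theorem each embeds in $\mathbb S^3$. So each $V_j$ is a handlebody, possibly a ball \cite[Theorem 5.2]{Hem}.

The spheres cutting off the summands bound disjoint balls $B_j\subset\mathbb S^3$. Each $B_j$ contains exactly one component $W_j$ of $W$, and $\mathbb S^3\setminus\Int W_j\cong V_j$. After an isotopy of these spheres inside $V$, we may assume that no $B_j$ contains $\infty$.

The handlebody $\mathbb S^3\setminus\Int W_j$ is a ball around $\infty$ with $1$-handles attached. Therefore $W_j$ is a ball from which tubular neighborhoods of disjoint properly embedded arcs have been removed. In other words, $W_j$ is isotopic in $\R^3$ to a drilled ball.

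Shrinking and moving the balls $B_j$, we see that $W$ is isotopic to a union of drilled balls placed as in Lemma \ref{lem:split}. By Lemmas \ref{lem:drill} and \ref{lem:split}, that body spans finitely many films.
\end{proof}

\appendix

\section{A local barrier}\label{app:barrier}

\begin{lemma}\label{lem:barrier}
Let $Y$ be a piece or a connected covering space of a piece, and let $y_0$ be a point of a face $G$. Then $y_0$ has a neighborhood $U$ in $\wY$ such that
\[
P(D\setminus C_G)\leq P(D)
\]
for every set $D\subset\wY$ of finite perimeter for which $D\cap C_G$ has compact closure in $U$.
\end{lemma}

\begin{proof}
We first construct a smooth unit vector field $Z$ on $U\cap(C_G\cup G)$ with three properties:
\begin{itemize}
\item along $G$, it is the unit normal pointing out of $C_G$;
\item $\dv Z\leq0$;
\item along $C_G\cap\partial\wY$, its inner product with the outer normal of $\wY$ is non-negative.
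\end{itemize}
If $G$ lies over $S$, take the inward radial field.

Otherwise, choose a smooth function $\psi>0$ near $y_0$ in $G$ such that $L\psi<0$, and $\partial_\eta\psi>q\psi$ on $\partial G$. If $y_0\notin\partial G$, take $\psi=1-b\,\mathrm{dist}(\cdot,y_0)^2$ with $b$ large. If $y_0\in\partial G$, take $\psi=1-ad-bd^2$, where $d$ is the distance to $\partial G$; here we first choose $a>\sup|q|$ and then choose $b$ large. In both cases the inequalities hold on a small neighborhood of $y_0$.

The graphs of $s\psi$, for small $s\leq0$, foliate a neighborhood of $y_0$ in $C_G\cup G$. Let $Z$ be their unit normal field, pointing towards increasing $t$. By \eqref{eq:lin}, for small $s\leq0$,
\[
\dv Z=-sL\psi+O(s^2)\leq0,\qquad
\Theta(s\psi)=-s(\partial_\eta\psi-q\psi)+O(s^2)\geq0 .
\]
So $Z$ has the three properties.

Let $\chi^-$ be the trace on $G$ of the characteristic function of $D$, taken from $C_G$. The divergence theorem for $Z$ on $D\cap C_G$ gives
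\[
\int_G\chi^-\leq P(D;C_G).
\]
Put $G_0=G\cap\Int\wY$, and let $\chi^+$ be the trace on $G_0$ from the other side. Then
\[
P(D\setminus C_G)-P(D)
=\int_{G_0}\big(\chi^+-|\chi^+-\chi^-|\big)-P(D;C_G)
\leq\int_{G_0}\chi^--P(D;C_G)\leq0.\qedhere
\]
\end{proof}

\section{An arithmetic lemma}\label{app:arith}

This lemma is due to Song \cite{Song}. We include a proof for completeness.

\begin{lemma}\label{lem:arith}
Let $a_1,\dots,a_k>A>0$. Suppose that $\omega_{p+1}\geq\omega_p+A$ for all $p$, and that each $\omega_p$ is an integer multiple of some $a_i$. Then $\liminf_{p\to\infty}\omega_p/p>A$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ with $A+3\delta\leq\min_ia_i$, and let
\[
R=\{x\in\R:\ \mathrm{dist}(x,a_i\Z)<\delta\text{ for all }i\}.
\]
The closure of the diagonal image of $\R$ in $\prod_i\R/a_i\Z$ is a compact group. Hence finitely many translates of $R$ cover $\R$, and so $R$ meets every interval of some fixed length.

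For $x\in R$, the interval $[x+\delta,x+A+2\delta]$ contains no multiple of any $a_i$. Thus there is $\Lambda$ such that every open interval of length $\Lambda$ contains an interval of length $A+\delta$ that avoids the sequence $(\omega_p)$.

Between $\omega_1$ and $\omega_p$ there are at least $\lfloor(p-1)A/\Lambda\rfloor$ disjoint intervals of this kind. A gap $(\omega_j,\omega_{j+1})$ that contains $r\geq0$ of them has length at least $A+r\delta$. Summing over the gaps gives
\[
\omega_p-\omega_1\geq(p-1)A+\delta\lfloor(p-1)A/\Lambda\rfloor ,
\]
and the lemma follows.
\end{proof}

\end{document}
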